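\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

{\Large\bfseries\scshape Layouts of Near-Ramanujan Graphs}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\emph{Abstract.} For every $d\geq3$ we prove that there is an infinite family of $d$-regular bipartite graphs with second eigenvalue $2\sqrt{d-1}+o(1)$ and logarithmic girth, each of which is the union of a bounded number of monotone matchings. These graphs have bounded page-number, queue-number and track-number, and the eigenvalue bound is best possible. The proof has two parts. The first is a short probabilistic construction of monotone expanders, which replaces the work of Bourgain and Yehudayoff on $\mathrm{SL}_2(\mathbb R)$. The second shows that every sufficiently good regular bipartite expander of suitable degree becomes near-Ramanujan when its vertices are split appropriately.

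\section{Introduction}

Sparse graphs can be highly connected and still admit very restricted layouts. This paper asks whether such layouts limit the quality of an expander, and shows that in spectral terms they do not.

For a regular bipartite multigraph $G$, let $\lambda(G)$ be the second largest eigenvalue of its adjacency matrix. Equivalently, $\lambda(G)$ is the second largest singular value of its biadjacency matrix. The Alon--Boppana bound \cite{Nilli} says that large $d$-regular graphs satisfy $\lambda(G)\geq2\sqrt{d-1}-o(1)$. An infinite family of $d$-regular bipartite graphs is \emph{near-Ramanujan} if $\lambda(G)\leq2\sqrt{d-1}+o(1)$ as $|V(G)|\to\infty$. See \cite{HLW} for background.

\subsection{Monotone Layouts}

Suppose that both colour classes of a bipartite graph are linearly ordered. A matching is \emph{monotone} if it defines an increasing partial map from one class to the other. The graph is \emph{$K$-monotone} if $K$ monotone matchings cover its edges. It is a \emph{bipartite $\epsilon$-expander} if both classes have the same size $n$, and every set $S$ of at most $n/2$ vertices in the first class has at least $(1+\epsilon)|S|$ neighbours.

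Dvir and Shpilka \cite{DS} found $O(\log n)$-monotone expanders, and Dvir and Wigderson \cite{DW} reduced the logarithm to an iterated logarithm. A constant was achieved by Bourgain \cite{Bourgain} and Bourgain and Yehudayoff \cite{BY}.

\begin{thm}[\cite{Bourgain,BY}]\label{BY}
For some $K$ and $\epsilon>0$, there are arbitrarily large $K$-monotone bipartite $\epsilon$-expanders.
\end{thm}

Their proof, like the later one in \cite{BIS}, rests on a deep spectral gap theorem for dense subgroups of $\mathrm{SL}_2(\mathbb R)$. Dujmovi\'c, Sidiropoulos and Wood \cite{DSW} deduced that $K=3$ suffices for some small $\epsilon$, and pointed out that no probabilistic proof of Theorem~\ref{BY} was known. Section~\ref{Towers} gives an elementary probabilistic proof.

Jeronimo, Mittal, Roy and Wigderson \cite{JMRW} amplified Theorem~\ref{BY} to obtain $d^{O(1)}$-monotone graphs of degree $d$ with $\lambda\leq d^{1/2+o(1)}$, where the $o(1)$ term tends to $0$ as $d\to\infty$. Our main result reaches the Alon--Boppana bound, and does so for every degree.

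\begin{thm}\label{Main}
For every $d\geq3$ there is a near-Ramanujan family of $d$-regular bipartite graphs that are $d^{O(1)}$-monotone and have girth $\Omega(\log_d n)$, where $n$ is the number of vertices.
\end{thm}

\subsection{Book Embeddings, Queue Layouts and Track Layouts}

Place the vertices of a graph on a line. A \emph{page} is a set of edges no two of which cross, and a \emph{queue} is a set of edges no two of which are nested. The \emph{page-number} and \emph{queue-number} are the least numbers of pages and of queues that cover the edges, over all vertex orders. The \emph{track-number} is the least number of ordered independent sets that partition the vertices with no two edges crossing between the same two sets. Separators in graphs of bounded page-number were studied by Galil, Kannan and Szemer\'edi \cite{GKS}, in connection with simulations of Turing machines.

List the first colour class of a monotone graph and then the second. Each monotone matching is a queue in this order, and is a page if the second class is reversed (see \cite{DSW}). Track-number is bounded by a function of queue-number \cite{DPW}. So Theorem~\ref{Main} implies:

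\begin{thm}\label{Layouts}
For every $d\geq3$ there is a near-Ramanujan family of $d$-regular bipartite graphs with page-number $d^{O(1)}$, queue-number $d^{O(1)}$, and bounded track-number.
\end{thm}

\subsection{Splitting}

A \emph{splitting} of a multigraph is obtained by replacing each vertex by several copies, and giving each of its incident edges to one copy. Splitting does not decrease the girth. It also preserves monotone matchings, provided the copies of each vertex are placed consecutively. Theorem~\ref{Main} comes from the following result, which applies to arbitrary expanders.

\begin{thm}\label{Split}
There is a constant $\gamma>0$ such that for all $d\geq3$ and $\epsilon>0$ the following holds for large $n$. Let $G$ be a $k$-regular bipartite multigraph with $n$ vertices in each class, where $k/d$ is a power of $2$ and $\lambda(G)\leq\gamma d^{-9}k$. Then $G$ has a $d$-regular splitting $G'$ with $\lambda(G')\leq2\sqrt{d-1}+\epsilon$ and girth at least $\gamma\log_d|V(G')|$.
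\end{thm}

In fact, every family of expanders contains a near-Ramanujan family, up to bounded stretch and congestion. Below, $G^p$ is the $p$-th power of $G$ and $\boxtimes$ is the strong product.

\begin{cor}\label{Coarse}
Let $\mathcal G$ be an infinite family of graphs with bounded degree and edge expansion bounded away from $0$, and let $d\geq3$. For some $p$ and $r$, there is a near-Ramanujan family $(G':G\in\mathcal G)$ of $d$-regular bipartite graphs such that $G'$ is a spanning subgraph of $G^p\boxtimes K_r$.
\end{cor}

\subsection{Discussion}

\paragraph{Tightness:} The eigenvalue in Theorems~\ref{Main}--\ref{Split} is optimal by the Alon--Boppana bound. The girth is optimal up to a constant factor by the Moore bound. The number of matchings in Theorem~\ref{Main} does not depend on the error term, but we do not determine its optimal dependence on $d$. Unlike those in \cite{BY,JMRW}, our graphs are not explicit.

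\paragraph{Lifts:} Marcus, Spielman and Srivastava \cite{MSS1} obtained bipartite Ramanujan graphs of every degree from the iterated 2-lifts of Bilu and Linial \cite{BL}. Iterated 2-lifts have bounded twin-width \cite{TW2}, but each lift can double the number of monotone matchings. Cyclic shifts, which are used in \cite{DS,DW} and were analysed as random lifts in \cite{ACKM}, have the same defect. We use only short shifts, so that very few edges wrap around. Short shifts miss certain low frequencies, and we cover these with a second tower of lifts at interleaved scales.

\paragraph{Methods:} Section~\ref{Girth} removes short cycles from an expander with the local lemma, an idea used by Kun \cite{Kun}. Section~\ref{Halving} uses the interlacing families and barrier functions of \cite{MSS2}, and a tree recursion in the style of Heilmann and Lieb \cite{HL}. The usual barrier estimate loses too much to give $2\sqrt{d-1}$. We remove the loss by trapping each barrier function between the barrier functions of two finite trees.

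\section{Two Tools}

We use Hoeffding's inequality, which also holds for sampling without replacement \cite{Hoeffding}. We also use the fact that in a graph of maximum degree $\Delta$, each vertex is in at most $(e\Delta)^m$ connected sets of size $m$.

\begin{lem}\label{LLL}
Consider finitely many events $A$, each determined by at most $\nu(A)$ of some independent random variables. Suppose that for each variable, the sum of $2^{\nu(A)}\Pr[A]$ over the events involving it is at most $\half$. Then with positive probability none of the events occurs.
\end{lem}

\begin{proof}
Apply the Lov\'asz Local Lemma with $x_A=2^{\nu(A)}\Pr[A]$. For each variable, the product of $1-x_A$ over the events involving it is at least $\half$.
\end{proof}

For a matrix $F$, let $F(S,T)$ be the sum of the entries with row in $S$ and column in $T$.

\begin{lem}\label{Disc}
Let $F$ be a real matrix whose rows and columns have $\ell_1$-norm at most $2D$. Let $\Gamma$ be a bipartite graph on the rows and columns that contains the support of $F$. Suppose that $|F(S,T)|\leq\beta D(|S|+|T|)$ whenever $S\cup T$ is connected in $\Gamma$. Then $\|F\|\leq C_1\beta^{2/5}D$ for an absolute constant $C_1$.
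\end{lem}

\begin{proof}
Since $\|F\|\leq2D$, we may assume that $\beta\leq1$. Summing over components extends the hypothesis to all $S$ and $T$. Also $|F(S,T)|\leq2D\min\{|S|,|T|\}$. Multiplying the two bounds gives $|F(S,T)|\leq\alpha\sqrt{|S||T|}$ with $\alpha=2\sqrt\beta D$.

Bilu and Linial \cite[Lemma~3.3]{BL} proved that a real symmetric matrix with zero diagonal and row $\ell_1$-norms at most $2D$, satisfying this bound for all disjoint $S$ and $T$, has norm $O(\alpha(1+\log(2D/\alpha)))$. By the Cauchy--Schwarz inequality, this applies to $\left(\begin{smallmatrix}0&F\\F^\top&0\end{smallmatrix}\right)$.
\end{proof}

\section{Towers of Shifts}\label{Towers}

This section proves Theorem~\ref{BY}. Fix $\beta>0$ with $2C_1\beta^{2/5}\leq\frac14$, and then fix a sufficiently large integer $q$.

Permutations $\pi_1,\dots,\pi_q$ of a set $X$ define a multigraph with edges $x\pi_j(x)$. Given \emph{shifts} $s_j:X\to\mathbb Z_M$, the \emph{lift} consists of the permutations
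$$(x,y)\mapsto(\pi_j(x),\,y+s_j(x))$$
of $X\times\mathbb Z_M$. Let $\chi_\xi(y):=\exp(2\pi\sqrt{-1}\,\xi y/M)$, where $-M/2<\xi\leq M/2$. Define $T_\xi$ by
$$(T_\xi g)(x):=\sum_{j=1}^q\chi_\xi(s_j(x))\,g(\pi_j(x)).$$
This is how the sum of the lifted permutations acts on functions of the form $g(x)\chi_\xi(y)$.

\begin{lem}\label{Shift}
Let $i\geq2$, and let $M$ be a power of $q$ with $q^{20i}\leq M\leq q^{60i}$. If the multigraph on $X$ has girth at least $i$, then there are shifts with values in $\{0,\dots,M/q^i-1\}$ such that the lift has girth at least $i+2$, and $\|T_\xi\|\leq q/2$ whenever $|\xi|\geq2q^i$.
\end{lem}

\begin{proof}
Choose the shifts independently and uniformly. Regard the $q$ shifts at each $x\in X$ as one variable.

A cycle of length at most $i+1$ in the lift projects to a non-backtracking closed walk. This walk is shorter than twice the girth, so it is a cycle. Its signed sum of shifts is $0$, which for a given cycle has probability at most $q^i/M\leq q^{-19i}$. These events contribute at most $2(4q)^{i+1}q^{-19i}\leq\frac14$ to the sum in Lemma~\ref{LLL}.

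Let $\Gamma$ join row $x$ to column $\pi_j(x)$ for all $x$ and $j$. It has degree $q$ and girth at least $i$. Let $F$ be the real or imaginary part of $T_\xi-\E T_\xi$, and let $S\cup T$ be a connected set of $m$ vertices in $\Gamma$. If $m<i$ then $S\cup T$ induces a tree, so $|F(S,T)|\leq2m\leq\beta qm$. If $m\geq i$, we use that $F(S,T)$ is a sum of at most $qm$ independent centred terms, each lying in an interval of length $2$. Thus
$$\Pr[\,|F(S,T)|>\beta qm\,]\leq2e^{-\beta^2qm/2}.$$
There are $2M\leq2q^{60m}$ choices for $F$. So these events contribute at most
$$\sum_{m\geq i}4q^{60m}(2eq)^me^{-\beta^2qm/2}\leq\tfrac14 .$$

By Lemmas~\ref{LLL} and \ref{Disc}, some choice of shifts gives the required girth, and gives $\|T_\xi-\E T_\xi\|\leq q/4$ for all $\xi$. Summing a geometric series shows that $|\E\chi_\xi(s_j(x))|\leq q^i/(2|\xi|)$. Hence $\|\E T_\xi\|\leq q/4$ when $|\xi|\geq2q^i$.
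\end{proof}

\begin{proof}[Proof of Theorem~\ref{BY}]
Let $b_i:=10i^2$, and let $J\geq4$. The vertices are the $N=q^{b_J}$ strings of $b_J$ digits in base $q$, in lexicographic order. For $2\leq i<J$, \emph{letter $i$} of a string consists of its digits in positions $b_i+1,\dots,b_{\min\{i+2,J\}}$. We read it as an element of $\mathbb Z_{M_i}$, where $q^{20i}\leq M_i\leq q^{60i}$.

We build two \emph{towers}, each consisting of $q$ permutations. The even tower starts with the permutations $x\mapsto x+j$ modulo $q^{b_2}$, for $j\in[1,q]$, acting on the first $b_2$ digits. These define a graph of girth $3$. We lift them to letters $2,4,6,\dots$ in turn using Lemma~\ref{Shift}. The odd tower starts in the same way on the first $b_3$ digits, and is lifted to letters $3,5,7,\dots$. Let $H$ be the multigraph formed by both towers, together with a \emph{top edge} between any two strings that differ only in their first $b_3$ digits.

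\smallskip\emph{Expansion.} We claim that every set $S$ with $|S|\leq N/2$ is left by at least $h|S|$ edges of $H$, where $h:=q/8$.

For $2\leq i<J$, let $W_i$ be the space of functions of the first $b_{i+1}$ digits that are orthogonal to all functions of the first $b_i$ digits. Let $W_{\rm top}$ be the space of mean-zero functions of the first $b_3$ digits. For each tower, let $O$ be the sum of those $W_i$ with $i\geq3$ whose parity is \emph{opposite} to that of the tower. The space of mean-zero functions is the orthogonal sum of $W_{\rm top}$ and the two spaces $O$.

Fix a tower, and let $T$ be the average of its $q$ permutation operators. The space of all functions is an orthogonal sum of $T$-invariant subspaces. One consists of the functions of the starting digits. The others are indexed by a letter $i$ of the tower and a frequency $\xi\neq0$, and consist of the functions $g(x)\chi_\xi(y)$, where $x$ is the first $b_i$ digits and $y$ is letter $i$. Let $V$ be the sum of the starting subspace and the subspaces with $|\xi|<2q^i$. Then $\|T\|\leq1$, and $T$ has norm at most $\half$ on $V^\perp$. So for every $f$,
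\begin{equation}\label{energy}
\mathrm{Re}\,\langle f,(I-T)f\rangle\geq\half\,\mathrm{dist}(f,V)^2 .
\end{equation}

The space $V$ is almost orthogonal to $O$. Indeed, the starting subspace is orthogonal to $O$. Let $v\in V$ be a combination of the functions belonging to letter $i$. Then $v\in W_i\oplus W_{i+1}$, where $W_J:=0$. Its component in $W_{i+1}$ is obtained by subtracting its averages over intervals of $\ell:=M_iq^{b_i-b_{i+1}}$ consecutive values of $y$. The norm of this component is at most
$$\max_{0\leq s<\ell}\|v(x,y+s)-v(x,y)\|\leq2\pi\cdot2q^i\cdot\frac{\ell}{M_i}\,\|v\|\leq\tfrac1{20}\|v\|.$$
Different letters of the tower give orthogonal spaces $W_i\oplus W_{i+1}$. So every $v\in V$ has a projection of norm at most $\frac1{20}\|v\|$ on $O$.

Now let $f:=\one_S-|S|/N$, so that $\|f\|^2\geq|S|/2$. One of $W_{\rm top}$ and the two spaces $O$ receives a projection of $f$ of norm at least $\|f\|/\sqrt3$. If it is the space $O$ of a tower, then $\mathrm{dist}(f,V)\geq\half\|f\|$. By \eqref{energy}, the number of edges of that tower leaving $S$ is
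$$2q\langle f,(I-T)f\rangle\geq\tfrac q4\|f\|^2\geq h|S|.$$
Otherwise it is $W_{\rm top}$. Let $R$ be the projection that averages over the first $b_3$ digits. Since $R$ annihilates $W_{\rm top}$, the number of top edges leaving $S$ is $q^{b_3}\|f-Rf\|^2\geq q^{b_3}\|f\|^2/3\geq h|S|$. This proves the claim.

\smallskip\emph{Monotonicity.} Let $Z$ be the set of tower edges for which the shift wraps around modulo $M_i$ in some letter $i$. Then $|Z|\leq qN\sum_{i\geq2}q^{-i}=N/(q-1)$. Fix a permutation of a tower, and consider two strings with the same first $b_3$ digits whose edges are not in $Z$. The two strings receive the same shifts up to and including the first letter in which they differ, so their order is preserved. The top edges between two given prefixes also preserve order. Hence $H-Z$ is covered by a number of increasing partial maps that depends only on $q$.

\smallskip\emph{Pruning.} Starting from $H-Z$, repeatedly delete a nonempty set $S$ that contains at most half of the remaining vertices and sends fewer than $h|S|/2$ edges to the other remaining vertices. At any time, the set $Y$ of deleted vertices is left by at most $|Z|+h|Y|/2$ edges of $H$. Suppose that $|Y|$ reaches $N/4$. When this first happens, $|Y|\leq5N/8$, so at least $3h|Y|/5$ edges of $H$ leave $Y$. Thus $|Y|\leq10|Z|/h<N/4$, which is a contradiction.

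So we end with a graph on at least $3N/4$ vertices with bounded degree and edge expansion at least $h/2$. Take two ordered copies of its vertex set. Join them by the restrictions of the above partial maps, by their inverses, and by the identity. The result is an $O(1)$-monotone bipartite $\Omega(1)$-expander.
\end{proof}

\section{Splitting for Girth}\label{Girth}

\begin{lem}\label{Coarsesplit}
Let $G$ be a $k$-regular bipartite multigraph with $n$ vertices in each class and $\lambda(G)\leq\eta k$. Let $D\geq4$ divide $k$. Then $G$ has a $D$-regular splitting $G'$ with
$$\lambda(G')/D\leq\eta+C_2(\ln k/D)^{1/5},$$
where $C_2$ is an absolute constant. If $\eta D\le\frac1{100}$, then $G'$ can also be taken to have girth at least $\log(n/16)/\log(8D)$.
\end{lem}

\begin{proof}
Give each vertex $r:=k/D$ copies. Distribute its edges uniformly at random, $D$ to each copy, independently for different vertices. Let $B$ be the biadjacency matrix of the result, and let $F:=B-\E B$. The matrix $\E B$ is the tensor product of the biadjacency matrix of $G$ with the $r\times r$ matrix whose entries all equal $r^{-2}$. So $\lambda(G')\leq\eta D+\|F\|$.

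Let $\Gamma$ join two copies whenever their original vertices are adjacent. It has maximum degree at most $k^2$. Let $S\cup T$ be a connected set of $m$ vertices in $\Gamma$, and let $\beta:=\sqrt{20\ln k/D}$. Given the choices in the second class, $B(S,T)$ is a sum of at most $Dm$ values in $[0,1]$, sampled without replacement at each vertex of the first class. Its conditional expectation is a sum of the same kind over the second class. Two applications of Hoeffding's inequality give
$$\Pr[\,|F(S,T)|>\beta Dm\,]\leq4e^{-\beta^2Dm/2}=4k^{-10m}.$$
At most $r(ek^2)^m\leq k^{4m}$ such sets contain a copy of a given vertex. So these events contribute at most $\sum_{m\geq1}4\cdot2^mk^{-6m}\leq\frac14$ to the sum in Lemma~\ref{LLL}.

Now suppose that $\eta D\leq\frac1{100}$. A cycle of length $\ell$ in $G'$ comes from a closed trail in $G$. If the trail visits a vertex $j$ times, then $j\leq r\leq k/4$, and $j$ specified pairs of edges must go to $j$ distinct copies. This has probability at most $(rD^2)^j/(k/2)^{2j}=(4D/k)^j$. So the trail becomes a cycle with probability at most $(4D/k)^\ell$. At most $k^\ell(1/n+\eta^\ell)$ closed walks of length $\ell$ start at a given vertex. Hence the trails with $(8D)^\ell\leq n/16$ contribute at most
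$$\sum_{\ell\geq2,\ (8D)^\ell\leq n/16}(8D)^\ell(1/n+\eta^\ell)\leq\tfrac14 .$$
The result follows from Lemmas~\ref{LLL} and \ref{Disc}.
\end{proof}

\section{Halving}\label{Halving}

Define $\Lambda_d(\rho):=(d-1)\rho+1/\rho$. This function has its minimum $2\sqrt{d-1}$ at $\rho=1/\sqrt{d-1}$, and increases from there. The next lemma says that the degree can be halved with almost no increase in $\rho$.

\begin{lem}\label{Halve}
For all $d\geq3$, $\rho>1/\sqrt{d-1}$ and $\epsilon>0$, there is an integer $g$ such that every $2d$-regular bipartite graph $G$ with girth at least $g$ and $\lambda(G)\leq\Lambda_{2d}(\rho)$ has a $d$-regular splitting $G'$ with $\lambda(G')\leq\Lambda_d(\rho)+\epsilon$.
\end{lem}

The rest of this section proves Lemma~\ref{Halve}. Throughout, $k:=2d$ and $c:=d/(k-1)$.

\subsection{Stable Polynomials}

A real polynomial $P$ is \emph{stable} if it has no zero with all variables in the open upper half-plane. A real point $\zeta$ is \emph{above the roots} of $P$ if $P>0$ at every point that is coordinatewise at least $\zeta$. The \emph{barrier function} of variable $j$ is $\Phi_j(P):=\partial_jP/P$. We use the following standard facts; see \cite{MSS2}.

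\begin{itemize}
\item[(S1)] If $M$ is real symmetric and each $A_j$ is positive semidefinite, then $\det(M+\sum_jz_jA_j)$ is stable or zero. This property is preserved by $1-c\partial_j$, and by giving a variable a real value.
\item[(S2)] Above the roots of a stable polynomial, each barrier function is nonnegative and is nonincreasing in every variable. Each barrier function has nonpositive imaginary part when all variables are in the upper half-plane.
\item[(S3)] If $w$ is a random vector, then $\E\det(M-ww^\top)=(1-\partial_z)\det(M+z\,\E ww^\top)|_{z=0}$.
\item[(S4)] If $w_1,w_2,\dots$ are finitely many independent random vectors with finite support, then for some outcome, the largest eigenvalue of $\sum_jw_jw_j^\top$ is at most the largest root of its expected characteristic polynomial.
\end{itemize}

We also need one consequence of (S2).
\begin{itemize}
\item[(S5)] Start above the roots of a stable polynomial $P$, and lower one coordinate. The point stays above the roots until $P$ vanishes there.
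\end{itemize}
Indeed, $P$ is nondecreasing above its roots. So a limit of points above the roots, at which $P\neq0$, is above the roots. Moreover, a point above the roots remains so when coordinate $j$ is lowered by less than $1/\Phi_j(P)$.

\subsection{The Random Splitting}

All matrices below are indexed by $E(G)$. For a vertex $v$, let $\one_v$ be the indicator vector of its $k$ edges. Let $I_v$ be the projection onto those coordinates, and let $\Pi_v:=I_v-\one_v\one_v^\top/k$. Let $J$ be the projection onto the constant vectors.

Independently for each $v$, split its edges into two sets of size $d$, uniformly at random. Let $\sigma_v$ be the vector with entries $1$ on one set, $-1$ on the other, and $0$ elsewhere. Then $\E\half\sigma_v\sigma_v^\top=c\Pi_v$. The matrix
$$N_v:=\half\one_v\one_v^\top+\half\sigma_v\sigma_v^\top$$
consists of two all-ones blocks of size $d$, one for each copy of $v$. So $L:=\sum_vN_v$ is the Gram matrix of the columns of the incidence matrix of the splitting $G'$. Its largest eigenvalue on the orthogonal complement of the constants is $d+\lambda(G')$.

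We pass to $L$ one vertex at a time, starting with deterministic matrices $\half\one_v\one_v^\top+a\Pi_v$ in place of the $N_v$. The number $a$ is chosen so that the two kinds of matrix behave almost identically on a tree. Let
$$u:=\frac1{(d-1)\rho},\qquad m:=d-1+\frac1u,\qquad t_0:=\frac1{(k-1)\rho},\qquad\kappa:=(d-1)u^2.$$
Then $m>d$ and $(k-1)t_0^2<\kappa<1$. For $0<t\leq t_0$, define
$$b:=\frac{t(m-d)}{1-t},\qquad a:=d-kb,\qquad x:=m+d-(k-1)t(m-d).$$
Direct substitution gives
\begin{equation}\label{ident}
m-a=b\Big(k-1+\frac1t\Big),\qquad x-m-a=t(m-a),\qquad x-2a=b(k+\lambda_t),
\end{equation}
where $\lambda_t:=(k-1)t+1/t$. At $t=t_0$ we have $x=m+um=d+\Lambda_d(\rho)$ and $a=cum/(1-t_0)$. We also have $u(m-c(k-2))=1-t_0$, and therefore $a(1-c(k-2)/m)=c$.

Fix $t$ slightly smaller than $t_0$; one more requirement on $t_0-t$ appears in Section~\ref{Trees}. Then
$$x\leq d+\Lambda_d(\rho)+\epsilon\qquad\text{and}\qquad\lambda_t>\Lambda_k(\rho).$$
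Since $a$ increases as $t$ decreases, we can fix $m'$ with $0<a<d<m'<m$ and
\begin{equation}\label{slack}
a\Big(1-\frac{c(k-2)}{m'}\Big)\geq c .
\end{equation}

Let $\omega:=2kb$. For $U\subseteq V(G)$, define a polynomial in variables $y_e$ for $e\in E(G)$ and $z_v$ for $v\notin U$ by
$$P_U:=\E\det\Big(\diag(y)+\omega J-\sum_{v\in U}N_v-\sum_{v\notin U}\big(\half\one_v\one_v^\top-z_v\Pi_v\big)\Big).$$
By (S3), $P_{U\cup\{v\}}=(1-c\partial_{z_v})P_U|_{z_v=0}$. So every $P_U$ is stable by (S1). It has degree at most $k-1$ in each $z_v$. We write $\Phi_v$ for the barrier function of $z_v$.

The \emph{base point} has every $y_e=x$ and every $z_v=-a$. There, a vertex $v\notin U$ contributes
$$N_v^0:=\half\one_v\one_v^\top+a\Pi_v=aI_v+b\one_v\one_v^\top$$
in place of $N_v$. By \eqref{ident}, the matrix that defines $P_\emptyset$ at the base point is
\begin{equation}\label{C0}
C_0=b\big((k+\lambda_t)I-(L_0-2kJ)\big),\qquad\text{where }L_0:=\sum_v\one_v\one_v^\top .
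\end{equation}
The eigenvalues of $L_0-2kJ$ lie in $[0,k+\Lambda_k(\rho)]$. So $C_0$ is positive definite, and the base point is above the roots of $P_\emptyset$.

For $v\notin U$, call $(U,v)$ \emph{good} if the base point, with $z_v$ lowered to $-m'$, is above the roots of $P_U$.

\begin{lem}\label{Step}
If $(U,v)$ is good, then the base point is above the roots of $P_{U\cup\{v\}}$. Moreover, $\Phi_w(P_{U\cup\{v\}})\leq\Phi_w(P_U)$ for every $w\notin U\cup\{v\}$, at every point that has $z_v=-a$ and is coordinatewise at least the base point.
\end{lem}

\begin{proof}
Fix such a point, and let only $z=z_v$ vary. Then $P_U$ is a positive multiple of $\prod_i(z+r_i)$, with at most $k-1$ factors and every $r_i>m'$. Let $\Sigma:=\sum_i1/r_i$. Then $c\Sigma\leq d/m'<1$. So $P_{U\cup\{v\}}=(1-c\Sigma)P_U|_{z=0}$ is positive, which proves the first claim.

Let $f(z):=\Phi_w(P_U)$. By (S2), this rational function has nonpositive imaginary part on the upper half-plane, and is nonnegative for large real $z$. Hence $f(z)=\alpha+\sum_i\beta_i/(z+r_i)$ with every $\beta_i\geq0$. Since $\partial_w\Phi_v=\partial_v\Phi_w$,
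$$\Phi_w(P_{U\cup\{v\}})-f(-a)=f(0)-\frac{cf'(0)}{1-c\Sigma}-f(-a)
=\sum_i\beta_i\Big(\frac c{r_i^2(1-c\Sigma)}-\frac a{r_i(r_i-a)}\Big).$$
The $i$-th bracket is nonpositive if and only if $c\leq a(1-c\sum_{j\neq i}1/r_j)$. This holds by \eqref{slack}.
\end{proof}

\subsection{Trees}\label{Trees}

Restrict $N_v^0$ and $N_v$ to the $k$ edges at $v$. Define
$$f_0(y):=\det(\diag(y)-N_v^0)\qquad\text{and}\qquad f_1(y):=\E\det(\diag(y)-N_v).$$
These polynomials are stable and symmetric, and have degree one in each variable. Since $N_v^0$ and $N_v$ have norm $d$, both polynomials and their first partial derivatives are positive when all $y_e>d$. For $\mu_1,\dots,\mu_{k-1}\geq m$, let
$$\Psi_i(\mu_1,\dots,\mu_{k-1}):=\frac{f_i}{\partial_kf_i}(\mu_1,\dots,\mu_{k-1},x).$$
By (S2), $\Psi_i$ is nondecreasing in each argument. When all arguments equal $\mu$, a Schur complement shows that $\Psi_0$ and $\Psi_1$ take the values
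$$\psi_0(\mu)=x-a-\frac{b(\mu-a)}{\mu-a-(k-1)b}\qquad\text{and}\qquad\psi_1(\mu)=x-\frac\mu{\mu-d+1}.$$
Both functions are increasing and concave on $[m,\infty)$. By \eqref{ident},
$$\psi_0(m)=m,\qquad\psi_1(m)=m+\delta,\qquad\psi_0'(m)=(k-1)t^2<\kappa,\qquad\psi_1'(m)=\kappa,$$
where $\delta:=(k-1)(t_0-t)(m-d)$. Therefore $\Psi_0$ and $\Psi_1$ take values in $[m,x]$, and
\begin{equation}\label{enter}
\psi_i(m+s)\leq m+\delta+\kappa s\qquad\text{for all }s\geq0.
\end{equation}
At $(m,\dots,m)$, the partial derivatives of $\Psi_i$ are nonnegative and sum to $\psi_i'(m)\leq\kappa$. We take $t$ so close to $t_0$ that, by continuity, this sum is at most $(1+\kappa)/2$ throughout the cube $[m,m+2\delta/(1-\kappa)]^{k-1}$.

Consider the infinite $k$-regular tree with root $v$. Let $B_R$ be the ball of radius $R$ about $v$, and let $E_R$ be the set of edges with an end in $B_R$. Such an edge is \emph{pendant} if its other end is not in $B_R$. Fix $U\subseteq B_R\setminus\{v\}$, and a \emph{boundary value} $\mu_e\in[m,x]$ for each pendant edge $e$. Let $Y$ be the diagonal matrix on $E_R$ with entry $\mu_e$ at each pendant edge and $x$ elsewhere. Define the \emph{tree polynomial}
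$$Q(z):=\E\det\Big(Y-\sum_{w\in U}N_w-\sum_{w\in B_R\setminus(U\cup\{v\})}N_w^0-\half\one_v\one_v^\top+z\Pi_v\Big).$$
Extend $\mu$ to $E_R$, working towards the root. If $w$ is the end of a non-pendant edge $e$ that is further from $v$, then $\mu_e$ is obtained from the values of the other edges at $w$ by applying $\Psi_1$ if $w\in U$, and $\Psi_0$ otherwise.

\begin{lem}\label{Tree}
Let $\mu\in[m,x]^k$ list the values of the edges at $v$. Then $Q$ is a positive multiple of
$$Q_\mu(z):=\det\big(\diag(\mu)-\half\one_v\one_v^\top+z\Pi_v\big),$$
all of whose roots are at most $-m$. Changing the boundary values changes $\mu$ by $o(1)$ as $R\to\infty$, uniformly in $U$.
\end{lem}

\begin{proof}
The \emph{branch} of an edge $e$ consists of $e$ and everything below it, where $v$ is at the top. Let $Z_e$ be the expected determinant of the matrix on this branch, using only $Y$ and the terms of the vertices below $e$. Let $Z_e'$ be the same quantity with row and column $e$ deleted. For a pendant edge, $Z_e=\mu_e$ and $Z_e'=1$.

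Let $e_1,\dots,e_{k-1}$ be the edges immediately below $e$. Their branches are independent, and each meets the rest of the matrix only in the row and column of its top edge. Expanding the determinant gives, for the appropriate $i\in\{0,1\}$,
$$Z_e=f_i\Big(\frac{Z_{e_1}}{Z'_{e_1}},\dots,\frac{Z_{e_{k-1}}}{Z'_{e_{k-1}}},x\Big)\prod_jZ'_{e_j},$$
and the same formula for $Z'_e$ with $\partial_kf_i$ in place of $f_i$. By induction, $Z'_e>0$ and $Z_e/Z'_e=\mu_e$. The same expansion at $v$ shows that $Q$ is a positive multiple of $Q_\mu$.

The matrix $mI-\half\one_v\one_v^\top+z\Pi_v$ has eigenvalues $m-d$ and $m+z$. So $Q_\mu$, which is real-rooted by (S1), is positive for $z>-m$.

Finally, by \eqref{enter} and monotonicity, all values beyond a bounded distance from the boundary lie in $[m,m+2\delta/(1-\kappa)]$. From there on, each level contracts the maximum difference between two solutions by the factor $(1+\kappa)/2$.
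\end{proof}

\subsection{The Induction}

\begin{lem}\label{Good}
If the girth of $G$ is sufficiently large, then every pair $(U,v)$ with $v\notin U$ is good.
\end{lem}

\begin{proof}
Otherwise there is a sequence of graphs $G$ with girth tending to infinity, each having a pair $(U,v)$ that is not good. In each graph choose this pair with $|U|$ minimum. By Lemma~\ref{Step}, or by \eqref{C0} if $U=\emptyset$, the base point is above the roots of $P_U$.

For $z\geq-a$, let $\varphi(z)$ be the value of $\Phi_v(P_U)$ at the base point with $z_v$ changed to $z$. Then
\begin{equation}\label{phi}
\varphi(z)=\sum_{i=1}^{k-1}\frac{s_i}{1+(z+a)s_i},
\end{equation}
where a root $-r_i$ in the variable $z_v$ gives $s_i=1/(r_i-a)>0$, and any remaining $s_i$ are $0$. Since $(U,v)$ is not good, (S5) implies
\begin{equation}\label{bad}
\max_is_i\geq\frac1{m'-a}.
\end{equation}

Identify the balls about $v$ with balls in the tree, as far as the girth allows. By passing to a subsequence, we may assume that $U\cap B_R$ is eventually constant for every $R$. Fix $R$. We bound $\varphi$ from both sides by tree polynomials for the set $U\cap B_R$. All limits are along the sequence of graphs.

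\smallskip\emph{Lower bound.} Let $y_e\to\infty$ for every edge $e\notin E_R$. By (S2), this does not increase $\Phi_v$. After division by the product of these $y_e$, the polynomial $P_U$ tends to the expected determinant of the principal submatrix on $E_R$. The entries of $\omega J$ tend to $0$, since $|E(G)|\to\infty$. A vertex outside $B_R$ affects only the diagonal entry of one pendant edge. That entry is $x-1=\psi_1(\infty)$ if the vertex is in $U$, and is $x-a-b=\psi_0(\infty)$ otherwise. Both numbers lie in $[m,x]$. Let $Q_R^-$ be the tree polynomial with these boundary values. Then, for $z\geq-a$,
$$\liminf\varphi(z)\geq(Q_R^-)'(z)/Q_R^-(z).$$

\smallskip\emph{Upper bound.} Obtain $U$ from $U\cap B_R$ by adding one vertex at a time. By the minimality of $U$, Lemma~\ref{Step} applies at every step. So $\varphi(z)$ is at most the value of $\Phi_v(P_{U\cap B_R})$ at the same point. At this point,
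$$P_{U\cap B_R}=\E\det(C_0+\Delta)=\det C_0\cdot\E\det(I+\Delta K_R).$$
Here $\Delta$ is a random matrix supported on $E_R\times E_R$, which depends only on $z$ and $U\cap B_R$, and $K_R$ is the principal submatrix of $C_0^{-1}$ on $E_R$.

Let $C_\infty:=b((k+\lambda_t)I-L_0)$ be the analogue of \eqref{C0} on the infinite tree. There $L_0$ has spectrum in $[0,k+2\sqrt{k-1}]$, which is contained in $[0,k+\Lambda_k(\rho)]$. Approximate $s\mapsto1/(k+\lambda_t-s)$ uniformly on the latter interval by a polynomial $p$. On $G$ we have
$$p(L_0-2kJ)=p(L_0)+(p(0)-p(2k))J,$$
and the entries of $p(L_0)$ on $E_R$ eventually equal those on the tree. Hence $K_R$ converges to the principal submatrix of $C_\infty^{-1}$ on $E_R$.

The inverse of this limit is the Schur complement of $C_\infty$ onto $E_R$. Since $C_\infty$ is positive definite with bounded inverse, this Schur complement is the limit of those of its truncations to finite depth. Eliminating a truncated branch iterates $\psi_0$, and the iterates converge to the fixed point $m$. So the Schur complement is $Y-\sum_{w\in B_R}N_w^0$, with all boundary values equal to $m$. Let $Q_R^+$ be the tree polynomial with these boundary values. We have shown that $P_{U\cap B_R}/\det C_0$ converges, as a polynomial in $z$, to a positive multiple of $Q_R^+$. Thus, for $z\geq-a$,
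$$\limsup\varphi(z)\leq(Q_R^+)'(z)/Q_R^+(z).$$

\smallskip\emph{Conclusion.} Let $R\to\infty$ along a subsequence. By Lemma~\ref{Tree}, both bounds converge to $Q_\mu'/Q_\mu$ for a single $\mu\in[m,x]^k$. So $\varphi(z)\to Q_\mu'(z)/Q_\mu(z)$ for every $z\geq-a$. In particular $\sum_is_i=\varphi(-a)$ is bounded, and we may assume that each $s_i$ converges. The limit of \eqref{phi} is then the rational function $Q_\mu'/Q_\mu$, whose poles are at most $-m$. Hence every $s_i$ has limit at most $1/(m-a)$. This contradicts \eqref{bad}, since $m'<m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Halve}]
By Lemmas~\ref{Step} and \ref{Good}, the base point is above the roots of $P_{V(G)}$. Thus $\E\det(yI+\omega J-L)>0$ for all $y\geq x$. The matrix $L+\omega(I-J)$ is a sum of independent positive semidefinite matrices of rank one, some of them deterministic. By (S4), for some outcome the largest eigenvalue of $L-\omega J$ is at most $x$. For this outcome, $d+\lambda(G')\leq x\leq d+\Lambda_d(\rho)+\epsilon$.
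\end{proof}

\section{The Main Proofs}

\begin{proof}[Proof of Theorem~\ref{Split}]
Let $C$ be a large absolute constant, and let $\gamma$ be small in terms of $C$. Among the numbers $2^jd$, let $D$ be the least that is at least $Cd^3$, and let $k_0$ be the least that is at least $D^6$.

The sum of the squared singular values of the biadjacency matrix gives $k^2+(n-1)\lambda(G)^2\geq nk$. So either $k>n/2$, or $\lambda(G)^2\geq k/2$ and hence $k\geq d^{18}/(2\gamma^2)$. In both cases $k\geq k_0$.

First use Lemma~\ref{Coarsesplit} repeatedly to halve the degree, until it equals $k_0$. The errors decrease geometrically with the degree, so the resulting splitting $G_1$ satisfies
$$\lambda(G_1)/k_0\leq\gamma d^{-9}+O\big((\ln k_0/k_0)^{1/5}\big)\leq1/(100D).$$
Now apply Lemma~\ref{Coarsesplit} once more to get a $D$-regular splitting $G_2$ with
$$\lambda(G_2)/D\leq1/(100D)+C_2(\ln k_0/D)^{1/5}\leq d^{-1/2}.$$
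If $G_1$ has $n_1\geq n$ vertices in each class, then $G_2$ has girth at least $\log(n_1/16)/\log(8D)$. Every $d$-regular splitting of $G_2$ has $2n_1k_0/d$ vertices, and so has the required girth when $n$ is large.

Write $D=2^jd$. Choose
$$1/\sqrt{d-1}<\rho_j<\dots<\rho_1<\rho_0<1\qquad\text{with}\qquad\Lambda_d(\rho_0)\leq2\sqrt{d-1}+\epsilon.$$
Then $\lambda(G_2)\leq D\rho_j\leq\Lambda_D(\rho_j)$. For $i=j,\dots,1$, Lemma~\ref{Halve} splits a $2^id$-regular graph with $\lambda\leq\Lambda_{2^id}(\rho_i)$ into a $2^{i-1}d$-regular graph with $\lambda\leq\Lambda_{2^{i-1}d}(\rho_{i-1})$. The girth needed for these $j$ steps depends only on $d$ and $\epsilon$, so it is available when $n$ is large. The last graph is $G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Take a $K$-monotone bipartite $\epsilon$-expander from Theorem~\ref{BY}, and identify both classes with $[1,n]$. Extend each of its $K$ matchings to a permutation by pairing the unmatched vertices in increasing order. Each of these permutations is $2$-monotone, as is its inverse. Let $A$ be the sum of their matrices, the transposes of their matrices, and enough identity matrices to give $2^s\geq4K$ summands, where $s$ is a constant.

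In the multigraph with adjacency matrix $A$, every set $S$ with $|S|\leq n/2$ is left by at least $\epsilon|S|$ edges. At least half of the summands are identities, so $A$ is positive semidefinite. By Cheeger's inequality \cite{HLW}, the nontrivial eigenvalues of $A/2^s$ lie in $[0,1-\tau]$ for a constant $\tau>0$.

Choose $p=O(\log d)$ with $(1-\tau)^p\leq\gamma d^{-9}$. Let $G$ be the bipartite multigraph with biadjacency matrix $dA^p$. It has degree $k=2^{sp}d$, and $\lambda(G)\leq\gamma d^{-9}k$. A composition of increasing partial maps is increasing, so $G$ is the union of $2^pk=d^{O(1)}$ monotone matchings. Every splitting of $G$ has the same property. Apply Theorem~\ref{Split}, letting its error term tend to $0$ slowly as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Coarse}]
Let $A$ be the adjacency matrix of $G\in\mathcal G$, with diagonal entries added so that all row sums equal a fixed power of $2$ that is at least twice the maximum degree. As above, Theorem~\ref{Split} applies to the biadjacency matrix $dA^p$ for a suitable constant $p$. Each vertex of $G$ gives rise to $r:=2k/d$ vertices of the splitting, where $k$ is the row sum of $dA^p$. Adjacent vertices of the splitting come from vertices at distance at most $p$ in $G$. For the finitely many graphs that are too small for Theorem~\ref{Split}, we may take $p$ large enough that $G^p$ is complete, and use any $d$-regular bipartite graph on the vertex set.
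\end{proof}

\section{Open Problems}

Are there infinitely many $d$-regular graphs of bounded page-number that satisfy $\lambda\leq2\sqrt{d-1}$ exactly? Our argument always leaves a small error, even though it uses interlacing families.

A $d$-regular graph needs at least $d$ monotone matchings. Do $O(d)$ matchings suffice in Theorem~\ref{Main}? In the spirit of \cite{DSW}, one can also ask whether there is a near-Ramanujan family of cubic graphs with page-number $3$, or with queue-number $2$.

Finally, it would be interesting to find the splitting in Theorem~\ref{Split} in polynomial time, and to know whether a spanning subgraph can be used in place of a splitting.

\end{document}
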